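# Non-uniqueness of positive bubbles for the fractional p-Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** If $s=1$ or $p=2$, the critical equation $(-\Delta)^s_pu=u^{p^*_s-1}$ in $\mathbb R^N$ has exactly one positive finite-energy solution, up to translations and dilations. We show that this classification fails for the fractional $p$-Laplacian. For large $p$ we construct $p^{1/2-o(1)}$ positive radial solutions with distinct energies, one of them strictly between the ground state energy and its double. Such examples exist in every dimension, and for every $s\in(0,1)$ in high dimensions. In the same regime the Sobolev extremals concentrate near a geometric sequence of spheres. We also disprove, for every $p\ne2$, the formula for the extremals conjectured by Brasco, Mosconi and Squassina.

## 1. Introduction

Let $N\ge1$, $0<s<1<p$ and $sp<N$. Put
$$\sigma=sp,\qquad \varepsilon=\frac\sigma N,\qquad q=p^*_s=\frac p{1-\varepsilon},\qquad \beta=\frac Nq=\frac{N-\sigma}p .$$
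Write $\delta u=u(x)-u(x')$, $dK=|x-x'|^{-N-\sigma}dx\,dx'$ and $J(t)=|t|^{p-2}t$. Let
$$E(u)=\iint|\delta u|^p\,dK,\qquad \mathcal D=\{u\in L^q(\mathbb R^N):E(u)<\infty\},\qquad \langle(-\Delta)^s_pu,\varphi\rangle=\iint J(\delta u)\,\delta\varphi\,dK .$$
We study weak solutions of
$$(-\Delta)^s_pu=u^{q-1},\qquad u>0,\qquad u\in\mathcal D. \tag{1.1}$$
Set
$$Q(u)=\frac{E(u)}{\|u\|_q^p},\qquad S=\inf Q,\qquad \mathcal N(u)=\Big(\frac{Q(u)}S\Big)^{1/\varepsilon}.$$
Minimizers of $Q$ are called extremals. The action $I(u)=\frac1pE(u)-\frac1q\|u\|_q^q$ satisfies $\max_{t>0}I(tu)=c_*\mathcal N(u)$, where $c_*=\frac sNS^{N/sp}$ is the ground state energy. For a solution of (1.1), $I(u)=c_*\mathcal N(u)$.

### Previous results

For $s=1$, the extremals were found by Aubin [Au] and Talenti [Ta]. They are the only positive finite-energy solutions. This is due to Caffarelli, Gidas and Spruck [CGS] for $p=2$, to Guedda and Véron [GV] for radial solutions, and to [DMMS, Ve, Sc] in general. For $p=2$ and $s<1$, the corresponding results are due to Lieb [Lb] and to Chen, Li and Ou [CLO].

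In these cases positive bubbles all carry the energy $c_*$. The resulting compactness in the window $(c_*,2c_*)$ is the basis of Coron's theorem [Co, MSS].

For $s<1$ and $p\neq2$, Brasco, Squassina and Yang [BSY] proved a global compactness theorem, under a half-space Liouville assumption that is not needed for radial sequences when $N\ge 2$. Its positive bubbles are the solutions of (1.1). Brasco, Mosconi and Squassina [BMS] proved that extremals decay like $|x|^{-(N-sp)/(p-1)}$. They conjectured that, up to the symmetries of $Q$, every extremal equals
$$U_1(x)=(1+|x|^{p'})^{-(N-sp)/p},\qquad p'=\tfrac p{p-1}.$$
The survey [MS, §3.1] discusses the classification problem and notes that it was unknown whether a multiple of $U_1$ solves (1.1). Later work gives sharp asymptotics for Hardy–Sobolev variants [MM, LSW]. To my knowledge, neither uniqueness nor non-uniqueness for (1.1) was known for any $s<1$, $p\ne2$.

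### New results

Fix $\kappa\in(0,\frac12)$ and consider the range
$$s\le1-\kappa,\qquad \kappa\le sp/N\le1-\kappa,\qquad p\ge p_0(\kappa), \tag{H}$$
where $p_0(\kappa)$ is sufficiently large. With suitable $\kappa$, this includes every dimension (take $s=N/2p$ and $p$ large) and every $s\in(0,1)$ (take $p=N/2s$ and $N$ large). Put
$$k_p=\sqrt p\,/(\log p)^6 .$$
In the statements below, $c>0$ depends only on $\kappa$.

**Theorem A.** *Assume (H). For every integer $k$ with $2\le k\le k_p$, equation (1.1) has a bounded, continuous, radially nonincreasing solution $u_k$ with*
$$k-e^{-c(\log p)^2}\le \frac{I(u_k)}{c_*}<k .$$
*In particular, no $u_k$ is an extremal, and no two of them are related by a translation and a dilation.*

**Corollary B.** *Assume (H), and let $\Omega\subset\mathbb R^N$ be any nonempty bounded open set. On $\{u\in\mathcal D:u=0\text{ off }\Omega\}$, the functional $I$ has a nonnegative Palais–Smale sequence with no convergent subsequence, at a level in $(c_*,2c_*)$.*

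The main tool is a refined Sobolev inequality. Let $\mathcal C$ be the cone of nonzero, nonnegative, radially nonincreasing functions in $\mathcal D$. Let $L$ be the unique positive root (see Lemma 2.1) of
$$\varepsilon\sinh(L+L/\beta)=\sinh(L/\beta).$$
For $u\in\mathcal C$, let $\nu_u$ be the image of the probability measure $u^qdx/\|u\|_q^q$ under the map $x\mapsto\beta\log|x|\in\mathbb T:=\mathbb R/L\mathbb Z$. Let $\Theta(u)$ be the largest $\nu_u$-measure of an arc of length $L/(2k_p)$.

**Theorem C.** *Assume (H). Then $\mathcal N(u)\,\Theta(u)\ge1-e^{-c(\log p)^2}$ for all $u\in\mathcal C$.*

For an extremal, $\mathcal N=1$. So almost all of its $L^q$ mass lies on shells around radii $r_0e^{jL/\beta}$, $j\in\mathbb Z$, and these shells fill only a fraction $1/(2k_p)$ of the logarithmic axis.

**Theorem D.** *For all $N\ge1$, $s\in(0,1)$ and $p\in(1,N/s)$ with $p\neq2$, no multiple of $U_1$ solves (1.1). In particular $U_1$ is not an extremal. Under (H), $\mathcal N(U_1)\ge c\,k_p$.*

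We do not decide whether the extremal itself is unique, and we do not use or decide the half-space assumption of [BSY].

### Method

In the variable $\tau=\beta\log|x|$, and for large $p$, the energy mainly couples points at distance $L$. Parts of a function lying in different residue classes modulo $L$ therefore barely interact (§2–3). This allows $k$ extremals to be interleaved. A barycenter argument in the spirit of [Co, BC] turns such configurations into a minimax level (§5). A neck analysis, modelled on the Pohozaev method of Schoen and Li [Li], shows that the level is attained by a single solution (§4).

We use three published results.

* Extremals exist and, up to sign and translation, lie in $\mathcal C$ [BMS, Proposition 3.1].
* Symmetric decreasing rearrangement does not increase $E$ [AL].
* If $p\ge2$, $u\in\mathcal D\cap L^\infty$ and $(-\Delta)^s_pu\in L^\infty$, then $u$ is continuous [BLS, Theorem 1.4].

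Under (H), constants $c,C$ depend only on $\kappa$, except in §4 and the first part of §6. The letter $\eta$ denotes any positive quantity bounded by $e^{-c(\log p)^2}$. Note that $p^C\eta$ is again such a quantity.

## 2. The energy in logarithmic coordinates

Write a radial function as $u(x)=e^{-\tau}w(\tau)$ with $\tau=\beta\log|x|$, and call $w$ its *profile*. The dilations $u\mapsto A^{-1}u(A^{-1/\beta}\,\cdot)$ preserve $E$ and $\|\cdot\|_q$, and they translate $w$. For $y>0$ define
$$Dw(\tau,y)=\frac{w(\tau)-e^{-y}w(\tau+y)}{1-e^{-y}}=w(\tau)+\frac{w(\tau)-w(\tau+y)}{e^y-1}.$$
Let $\theta$ be uniformly distributed on $\mathbb S^{N-1}$. Put $\lambda=(N+\sigma)/2$ and $\mathcal K(d)=\mathbb E\,(\cosh d-\theta_1)^{-\lambda}$. If $\beta\log|x'|=\tau+y$, then after integration over the angles,
$$\delta u=e^{-\tau}(1-e^{-y})Dw,\qquad dK=\text{const}\cdot e^{p\tau+py/2}\,\mathcal K(y/\beta)\,d\tau\,dy. \tag{2.1}$$
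Let $\mu$ be the probability measure on $(0,\infty)$ with density proportional to
$$m(y)=(2\sinh\tfrac y2)^p\,\mathcal K(y/\beta).$$
This function is $O(y^{p-1-\sigma})$ at $0$ and $O(e^{-\varepsilon qy})$ at $\infty$, so it is integrable. For a constant $\mathcal S>0$ we then have
$$\frac{Q(u)}S=\frac{\mathcal E(w)}{\mathcal S\,\|w\|^p_{L^q(\mathbb R)}},\qquad \mathcal E(w)=\iint|Dw|^p\,d\mu(y)\,d\tau. \tag{2.2}$$

If $u\in\mathcal C$, then $Dw\ge0$ and
$$w(\tau-t)\ge e^{-t}w(\tau)\ \ (t\ge0),\qquad w(\tau)^p\le ep\int_{\tau-1/p}^\tau w^p,\qquad \int w^p\le\mathcal E(w). \tag{2.3}$$
The first inequality is the monotonicity of $u$, and it implies the second. The third is the sharp Hardy inequality of [FS]. It follows from Jensen's inequality and the telescoping identity $w(\tau)=\sum_{j\ge0}(1-e^{-y})e^{-jy}Dw(\tau+jy,y)$. In particular $w$ is bounded and tends to $0$ at $\pm\infty$.

Under (H) we have $\beta=s(1-\varepsilon)/\varepsilon\le1/\kappa$, $N\le p/\kappa$, $q\le p/\kappa$ and $q-p\ge\kappa p$.

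**Lemma 2.1.** *Assume (H). Then $\kappa^2\le L\le\log(1/\kappa)$, and there is $y_0=y_0(\kappa)\in(0,\kappa^2/2]$ such that, for $0<h\le 1$,*
$$\mu((0,y_0])\le6^{-p},\qquad \mu(\{|y-L|\ge h\})\le p^Ce^{-cph^2},\qquad \mu([L+\tfrac1p,L+\tfrac2p])\ge p^{-C}.$$

*Proof.* Let $\bar{\mathcal K}(d)=\max_{0\le z\le1}(1-z^2)^{N/2}(\cosh d-z)^{-\lambda}$. For $0\le z<1$ we have the elementary cap bounds
$$cN^{-1/2}(1-z^2)^{(N-1)/2}\le\mathbb P(\theta_1\ge z)\le(1-z^2)^{(N-1)/2}.$$
They give $\mathcal K\ge cN^{-1/2}\bar{\mathcal K}$ and
$$\mathcal K(d)\le(\cosh d)^{-\lambda}+\lambda\int_0^1\frac{\mathbb P(\theta_1\ge z)\,dz}{(\cosh d-z)^{\lambda+1}}\le\Big(1+\frac{\pi\lambda}{d^2}\Big)\bar{\mathcal K}(d).$$
Write $d=y/\beta$ and $\phi(y)=\log(2\sinh\frac y2)+\frac1p\log\bar{\mathcal K}(d)$. Then
$$c\,p^{-1/2}e^{p\phi(y)}\le m(y)\le Cp\,(1+y^{-2})\,e^{p\phi(y)}. \tag{2.4}$$

The maximum defining $\bar{\mathcal K}$ is attained at the root $z\in(0,1)$ of $(1-\varepsilon)z^2-2z\cosh d+1+\varepsilon=0$, and $(\log\bar{\mathcal K})'=-\lambda\sinh d/(\cosh d-z)$. Substituting this root gives $2\phi'=X-Y$, where
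$$X=\coth\frac y2\ge 1,\qquad Y=\frac{\sqrt{\sinh^2d+\varepsilon^2}+\varepsilon\cosh d}{(1-\varepsilon)\sinh d}\ge 1.$$
The function $g(t)=(1-\varepsilon)t-(1+\varepsilon)/t$ satisfies $\kappa\le g'\le2$ on $[1,\infty)$. Also $g(X)=2/\sinh y-2\varepsilon\coth y$ and $g(Y)=2\varepsilon\coth d$. Hence
$$\phi'(y)=\frac{1-\varepsilon H(y)}{a(y)\sinh y},\qquad \kappa\le a(y)\le2,\qquad H(y)=\cosh y+\sinh y\coth d=\frac{\sinh(y+d)}{\sinh d}.$$
Since $1\le\coth d\le1+1/d$ and $\varepsilon(1+\beta)=1-(1-s)(1-\varepsilon)$,
$$\kappa e^y\le\varepsilon H(y)\le\varepsilon(1+\beta)e^y\le e^{y-\kappa^2}.$$
By the convexity of $t\coth t$,
$$y\,(\log H)'(y)=(y+d)\coth(y+d)-d\coth d\ge y\coth y-1>0.$$
So $\varepsilon H=1$ has a unique root $L$, and it lies in the stated interval. Moreover $(\log H)'\ge c$ on $[y_1,\infty)$, where $y_1=\kappa^2/2$. It follows that
$$\phi'(y)\ge c/y\ \text{ on }(0,y_1],\qquad \operatorname{sgn}(L-y)\,\phi'(y)\ge c\min\{|y-L|,1\},\qquad |\phi'|\le C\ \text{ on }[L,L+1].$$

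The last bound and (2.4) give $\int_{L+1/p}^{L+2/p}m\ge cp^{-3/2}e^{p\phi(L)}$. The other two give
$$\phi(y)\le\phi(L)-c\min\{|y-L|^2,|y-L|\},\qquad e^{p\phi(y)}\le(y/y_1)^{cp}e^{p\phi(y_1)}\quad(y\le y_1).$$
Integrating (2.4) and taking $y_0$ small proves the three estimates. ∎

## 3. The refined Sobolev inequality

Assume (H) and put
$$R=(\log p)^2,\qquad \zeta=R/p,\qquad h=R/\sqrt p,\qquad r=Rh .$$

**Lemma 3.1 (decoupling).** *Let $u\in\mathcal C$, and let $A_1,\dots,A_n\subset\mathbb T$ be arcs at mutual distance at least $r$. Then*
$$\sum_i\nu_u(A_i)^{1-\varepsilon}\le(1+\eta)\,Q(u)/S .$$

*Proof.* Let $w$ be the profile of $u$, and let $W(\tau)=\sup_tw(t)e^{-|t-\tau|/p}\ge w(\tau)$. By (2.3), $W(\tau)^p\le Cp\int w(t)^pe^{-|t-\tau|}dt$. Therefore
$$\int W^p\le Cp\,\mathcal E(w). \tag{3.1}$$
Since $\log W$ is $\frac1p$-Lipschitz and $e^{y/p}-1\le(e^y-1)/p$, we have $|DW-W|\le W/p$. Here and below, functions without an argument are evaluated at $\tau$. For any $z:\mathbb R\to[0,1]$,
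$$D(zW)=z\,DW+\frac{z(\tau)-z(\tau+y)}{e^y-1}\,W(\tau+y).$$
As $e^{y/p}/(e^y-1)\le1/y$, this gives
$$|D(zW)-zW|\le W\Big(\frac1p+\frac{|z(\tau)-z(\tau+y)|}y\Big). \tag{3.2}$$

*Localization.* Fix one arc, viewed as an $L$-periodic set $A\subset\mathbb R$, and let $d(\tau)=\operatorname{dist}(\tau,A)$. Define
$$f=(1-\zeta)W,\qquad \psi(t)=\exp\Big(\frac{L}{4h}\big(t-\frac r4\big)\Big),\qquad b_t=W\max\{1-\zeta,\ 1-(d-t)_+\},$$
$$v=\max\Big\{f,\ \sup_{0\le t\le r/4}\min\{w-\psi(t)W,\ b_t\}\Big\}.$$
The function $v$ has three properties.

1. $f\le v\le W$.
2. $v\ge w-\psi(d)W$. To see this, take $t=d(\tau)$ if $d(\tau)\le r/4$. Otherwise the right side is negative.
3. Where $v>f$, we have $d<r/4+\zeta$ and $v\le w-\psi(d-\zeta)W$. Indeed, $b_t=f$ whenever $t\le d-\zeta$.

We claim that
$$\mathcal E(v)\le\iint_{\{d(\tau)<r/2\}}(Dw)^p\,d\mu\,d\tau+\eta\int W^p. \tag{3.3}$$
By property 1 and (3.2),
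$$|Dv|\le3W\ \text{ for }y\ge h,\qquad 0\le Dv\le(1+C\zeta)W\ \text{ for }y\ge y_0. \tag{3.4}$$
We consider three ranges of $y$.

*(a) $y\le y_0$.* First let $y\le h$. If $d(\tau)\ge r/2$, then $v=f$ at both $\tau$ and $\tau+y$, so $|Dv|\le2W$. In general $v$ is built by maxima and minima, so $|Dv|$ is at most the supremum of $|Df|$, $|Db_t|$ and $|Dw-\psi(t)DW|$ over $0\le t\le r/4$. The first two are at most $3W$ by (3.2). The third is at most $\max\{Dw,2W\}$, since $\psi(t)\le1$. Together with (3.4), this shows that for all $y\le y_0$,
$$|Dv|^p\le\mathbf 1_{\{d<r/2\}}(Dw)^p+3^pW^p .$$
By Lemma 2.1 the last term contributes at most $2^{-p}\int W^p$.

*(b) $y>y_0$ and $|y-L|>h$.* By (3.4) and Lemma 2.1, this range contributes at most $e^{CR}p^Ce^{-cR^2}\int W^p$.

*(c) $|y-L|\le h$.* Here $Dv\ge0$. If $v(\tau)=f(\tau)$, then $Dv\le Df$ because $v\ge f$, and so $(Dv)^p\le e^{1-R}W^p$.

Otherwise $d(\tau)<r/2$. Periodicity gives $d(\tau+y)\le d(\tau)+h$. By properties 2 and 3,
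$$(1-e^{-y})(Dv-Dw)\le-\psi(d-\zeta)W(\tau)+e^{-y}\psi(d+h)W(\tau+y).$$
The right side is nonpositive, because $\psi(d+h)\le e^{L/2}\psi(d-\zeta)$ and $e^{-y}W(\tau+y)\le e^{-L/2}W(\tau)$. Thus $0\le Dv\le Dw$. This proves (3.3).

*Summation.* On $A$, properties 1 and 2 give $w\le(1+2\psi(0))v$, and $\psi(0)=e^{-LR/16}$. The Sobolev inequality for $v$, in the form (2.2), therefore yields
$$\mathcal S\Big(\int_Aw^q\Big)^{1-\varepsilon}\le(1+\eta)\,\mathcal E(v).$$
The sets $\{d<r/2\}$ belonging to different arcs are disjoint, and $n\le C\sqrt p$. Summing over the arcs and using (3.3) and (3.1) proves the lemma. ∎

**Proof of Theorem C.** Let $\ell=L/(2k_p)$ and $\tilde\nu=\nu_u/\Theta(u)$. Every arc of length at most $\ell$ has $\tilde\nu$-measure at most $1$.

Divide $\mathbb T$ into $\lceil2L/\ell\rceil$ equal blocks. Divide each block into $\lceil3^{1+1/\varepsilon}\rceil$ equal pieces, and select a piece of measure at most $3^{-1-1/\varepsilon}$. Divide the selected piece into $2n+1$ equal cells, where $n=\lceil\varepsilon^{-1}\log p\rceil$. The cells have length at least $c(\log p)^5/\sqrt p\ge r$. Call their measures $x_{-n},\dots,x_n$. In each block we delete cells as follows.

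* If $x_j^{1-\varepsilon}\ge x_{j-1}+x_j+x_{j+1}$ for some $|j|<n$, choose one such $j$ and delete the cells $j-1$ and $j+1$.
* Otherwise the numbers $M_i=3^{1/\varepsilon}\max_{|j|\le n-i}x_j$ satisfy $M_0\le1/3$ and $M_{i+1}\le M_i^{1/(1-\varepsilon)}$. Hence $x_0\le M_n\le3^{-p}$. Delete the cell $0$.

What remains of $\mathbb T$ is a union of arcs $A_i$ at mutual distance at least $r$. Each lies within two adjacent blocks, so $\tilde\nu(A_i)\le1$ and $\tilde\nu(A_i)^{1-\varepsilon}\ge\tilde\nu(A_i)$. In the first alternative, cell $j$ is itself one of the $A_i$, and its term also pays for the two deleted cells. Therefore
$$\sum_i\tilde\nu(A_i)^{1-\varepsilon}\ge\tilde\nu(\mathbb T)-C\sqrt p\;3^{-p}\ge\frac{1-\eta}{\Theta(u)}.$$
Lemma 3.1 now gives $Q(u)/S\ge(1-\eta)\Theta(u)^{-\varepsilon}$. Raise this to the power $1/\varepsilon$. ∎

## 4. A minimax principle without loss of compactness

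In this section $N$, $s$ and $p\ge2$ are fixed, constants may depend on them, and (H) is not needed. We write $u(\rho)$ for the value of $u$ on $|x|=\rho$.

By (2.3), a sequence $v_n\in\mathcal C$ that is bounded in $\mathcal D$ satisfies $v_n\le C|x|^{-\beta}$. By Helly's theorem, a subsequence converges pointwise off the origin to some $v\in\mathcal C\cup\{0\}$. Then $J(\delta v_n)\rightharpoonup J(\delta v)$ in $L^{p'}(dK)$, so $(-\Delta)^s_pv_n\to(-\Delta)^s_pv$ weakly.

For a vector field $X$ put
$$\Gamma_X=\operatorname{div}X(x)+\operatorname{div}X(x')-(N+\sigma)\frac{(X(x)-X(x'))\cdot(x-x')}{|x-x'|^2}.$$

**Lemma 4.1.** *Let $u\in\mathcal C$ solve $(-\Delta)^s_pu=g(u)$, where $g$ is continuous and $0\le g(t)\le C_0t^{q-1}$. Put $G(t)=\int_0^tg$ and $\Phi(\rho)=\int_{B_\rho}g(u)$. Then*
$$\iint_{|x|<\rho/2,\ |x'|>\rho}(\delta u)^{p-1}dK\le\Phi(\rho),\qquad u(\rho/2)-u(\rho)\le C\big(\rho^{\sigma-N}\Phi(\rho)\big)^{\frac1{p-1}}. \tag{4.1}$$
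*The function $u$ is bounded, continuous and positive. Moreover,*
$$\frac1p\iint|\delta u|^p\,\Gamma_X\,dK=\int G(u)\operatorname{div}X\qquad\text{for all }X\in C_c^\infty(\mathbb R^N;\mathbb R^N), \tag{4.2}$$
$$\int\big(qG(u)-ug(u)\big)=0. \tag{4.3}$$

*Proof.* Test the equation with a radially nonincreasing $\xi\in C_c^\infty(B_\rho)$ equal to $1$ on $B_{\rho/2}$. Since $J(\delta u)\delta\xi\ge0$, we get the first inequality in (4.1). The second follows from it by the monotonicity of $u$.

Let $a(\rho)=\sup_{|x|\le\rho}|x|^\beta u(x)$. By (2.3), $a(\rho)\to0$ as $\rho\to0$. We have $\Phi(\rho)\le Ca(\rho)^{q-1}\rho^\beta$, so (4.1) gives
$$a(\rho/2)\le2^{-\beta}a(\rho)\Big(1+Ca(\rho)^{\frac{q-p}{p-1}}\Big).$$
Thus $a(2^{-j})$ decays geometrically. The product of the last factors over $\rho=2^{-j}$ therefore converges, and $a(\rho)=O(\rho^\beta)$. So $u$ is bounded, and hence continuous by [BLS]. If $u$ vanished outside a ball, a nonzero nonnegative test function supported there would contradict the equation. So $u>0$.

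Let $u_t=u\circ(\mathrm{id}+tX)^{-1}$. A change of variables gives $E(u_t)=E(u)+t\iint|\delta u|^p\Gamma_XdK+O(t^2)$. Since $u$ is continuous and locally of bounded variation, $\|u_t-u\|_\infty\to0$ and $\|u_t-u\|_1=O(|t|)$. By the convexity of $E$,
$$\frac{E(u_t)-E(u)}p\ge\int g(u)(u_t-u)=\int\big(G(u_t)-G(u)\big)+o(t)=t\int G(u)\operatorname{div}X+o(t).$$
Both signs of $t$ are allowed, so (4.2) follows.

Finally take $X=\xi(x/n)x$ and let $n\to\infty$. Dominated convergence gives $E(u)=q\int G(u)$. Since also $E(u)=\int ug(u)$, we obtain (4.3). ∎

The next lemma says that a second bubble cannot concentrate inside a first one.

**Lemma 4.2.** *Let $v_n\in\mathcal C$ be bounded in $\mathcal D$ and solve $(-\Delta)^s_pv_n=g_n(v_n)$, with $g_n$ as in Lemma 4.1 and $C_0$ independent of $n$. Suppose that*
$$\int_{B_\rho}\big(qG_n(v_n)-v_ng_n(v_n)\big)\ge0\qquad\text{for all }\rho>0, \tag{4.4}$$
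*and that $v_n$ converges pointwise off the origin to a bounded $v\in\mathcal C$. Then $\sup_nv_n(0)<\infty$.*

*Proof.* Suppose that $v_n(0)\to\infty$ along a subsequence. Put $M=v(0+)>0$ and $\Phi_n(\rho)=\int_{B_\rho}g_n(v_n)$. Let $A$ be a large number, to be fixed at the end. Constants below are independent of $A$ and $n$, and $o(1)$ refers to $n\to\infty$ with $A$ fixed.

*Step 1: choice of a radius.* By dominated convergence, $\Phi_n(t)\le C_1t^N+o(1)$ uniformly for $t\le1$. Take $A>C_1$. If $\Phi_n(t)<At^N$ for all $t\in(0,1]$, then summing (4.1) over dyadic radii bounds $v_n(0)$ in terms of $A$. So for large $n$ there is a largest $\rho=\rho_n\in(0,1]$ with $\Phi_n(\rho)\ge A\rho^N$. It satisfies
$$\rho\to0,\qquad \Phi_n(\rho)=A\rho^N,\qquad \Phi_n(t)\le At^N\quad(\rho\le t\le1).$$
For fixed $t\le1/2$ and large $n$, dyadic summation of (4.1) gives
$$v_n(t)\le v_n(4\rho)\le v_n(\rho/2)\le v_n(t)+C(At^\sigma)^{\frac1{p-1}}.$$
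Letting $n\to\infty$ and then $t\to0$, we find that
$$v_n=M+o(1)\quad\text{uniformly on }\{\rho/2\le|x|\le4\rho\}. \tag{4.5}$$
Summing (4.1) over the dyadic radii between $|x|$ and $\rho$ gives $v_n(x)^{p-1}\le C+CA\rho^N|x|^{\sigma-N}$ for $|x|\le\rho/2$. Hence, for large $n$,
$$\int_{B_{2\rho}}v_n^{p-1}\le C\rho^N(1+A\rho^\sigma)\le C\rho^N. \tag{4.6}$$

*Step 2: a local Pohozaev identity.* Fix $\xi\in C_c^\infty(B_2)$ with $\xi=1$ on $B_1$. Let $X=\xi(x/\rho)x$, so that $|\Gamma_X|\le C$, and let $\varphi=(v_n-v_n(\rho))_+$. Put
$$Z=|\delta v_n|^p\,\Gamma_X-(N-\sigma)J(\delta v_n)\,\delta\varphi .$$
Subtract from (4.2) the equation tested with $\beta\varphi$. By (4.4) and (4.5),
$$\begin{aligned}\frac1p\iint Z\,dK&=\beta\int_{B_\rho}\big(qG_n(v_n)-v_ng_n(v_n)\big)+\beta v_n(\rho)\Phi_n(\rho)+\int_{B_{2\rho}\setminus B_\rho}G_n(v_n)\operatorname{div}X\\&\ge\big(\beta MA-C-o(1)\big)\rho^N.\end{aligned} \tag{4.7}$$

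*Step 3: an upper bound.* By symmetry it suffices to consider $|x|<|x'|$, where $\delta v_n\ge0$ and $|Z|\le C(\delta v_n)^p$. We have $Z=0$ unless $|x|<2\rho$ and $|x'|>\rho$. Split the remaining pairs into
$$\Omega_1=\{|x|\ge\tfrac\rho2,\ |x'|\le4\rho\},\qquad \Omega_2=\{|x|\ge\tfrac\rho2,\ |x'|>4\rho\},\qquad \Omega_3=\{|x|<\tfrac\rho2\}.$$

For $\Omega_1$, test the equation with $\min\{(v_n-v_n(4\rho))_+,\ v_n(\rho/2)-v_n(4\rho)\}$. By (4.5),
$$\iint_{\Omega_1}(\delta v_n)^p\,dK\le o(1)\,\Phi_n(4\rho)=o(\rho^N).$$

Put $e_n(x')=v_n(\rho/2)-v_n(x')$. On $\Omega_2$ we have $|Z|\le C(\delta v_n)^{p-1}e_n(x')$.

On $\Omega_3$ we use a cancellation. For $|x|<\rho/2$,
$$\frac{\Gamma_X-(N-\sigma)}{|x-x'|^{N+\sigma}}=\operatorname{div}_{x'}\frac{X(x')-x'}{|x-x'|^{N+\sigma}} .$$
The integral of this over $|x'|>\rho$ is zero, because the field vanishes on $|x'|=\rho$ and is $O(|x'|^{1-N-\sigma})$ at infinity. So on $\Omega_3$ we may subtract $\varphi(x)^p(\Gamma_X-N+\sigma)$ from $Z$. What is left is
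$$\big((\delta v_n)^p-\varphi(x)^p\big)(\Gamma_X-N+\sigma)+(N-\sigma)(\delta v_n)^{p-1}\big(\delta v_n-\varphi(x)\big).$$
Since $0\le\delta v_n-\varphi(x)\le e_n(x')$, this is also bounded by $C(\delta v_n)^{p-1}e_n(x')$.

By (4.1), $\iint_{\Omega_2\cup\Omega_3}(\delta v_n)^{p-1}dK\le\Phi_n(4\rho)+\Phi_n(\rho)\le CA\rho^N$. Fix $r_0\in(0,1)$. Where $|x'|\le r_0$, we have $e_n\le M-v(r_0)+o(1)$. Where $|x'|>r_0$, we use $e_n\le2M$ and (4.6). Altogether,
$$\frac1p\iint Z\,dK\le\Big(CA\big(M-v(r_0)\big)+C(r_0)+o(1)\Big)\rho^N .$$
Choose $r_0$ so that $C(M-v(r_0))\le\beta M/2$, and then choose $A$ large. This contradicts (4.7). ∎

**Theorem 4.3.** *Let $P\subset\mathbb R^j$ be compact and convex, with nonempty interior. Let $\gamma:P\to\mathcal C$ and $B:\mathcal C\to\mathbb R^j$ be continuous, with $B(tu)=B(u)$ for $t>0$. Suppose that, for some number $a$,*
$$Q\ge a\ \text{ on }B^{-1}(0),\qquad Q\circ\gamma<a\ \text{ on }\partial P,\qquad \deg(B\circ\gamma,\operatorname{int}P,0)\ne0 .$$
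*Then (1.1) has a bounded continuous solution $u\in\mathcal C$ with $a\le Q(u)\le\max_PQ\circ\gamma$.*

*Proof. Step 1: a compact problem.* We use a nonlinearity of the zero-mass type of [BL]. For small $\alpha>0$ let $F(t)=t^q\operatorname{sech}(\alpha\log t)$ and $f=F'$. Then $F$ is increasing and convex, $F\uparrow t^q$ as $\alpha\downarrow0$, and
$$tf(t)=\big(q-\alpha\tanh(\alpha\log t)\big)F(t). \tag{4.8}$$
For $u\in\mathcal C$, let $\pi u$ be the positive multiple of $u$ lying in $\mathcal M=\{u\in\mathcal C:\int F(u)=1\}$. Then $\pi$ is continuous, and $E(\pi u)\downarrow Q(u)$ as $\alpha\downarrow0$. By Dini's theorem this convergence is uniform on $\gamma(P)$. In particular $E(\pi\gamma)<a$ on $\partial P$ for small $\alpha$.

We deform by inverse iteration (compare [HL]). For $u\in\mathcal M$, the functional $z\mapsto\frac1pE(z)-\int f(u)z$ has a unique minimizer in $\mathcal D$. By rearrangement it lies in $\mathcal C$. By the uniform convexity of $\mathcal D$, it depends continuously on $f(u)\in L^{q'}$. Let $\hat u$ be its multiple lying on the hyperplane $\{z:\int f(u)(z-u)=0\}$. Then $\hat u$ is the unique minimizer of $E$ on this hyperplane.

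On the segment $[u,\hat u]$, convexity gives $E\le E(u)$ and $\int F\ge1$. Thus $\pi((1-t)u+t\hat u)$ is a homotopy in $\mathcal M$ from $u$ to $Tu:=\pi\hat u$, along which $Q\le E\le E(u)$.

Over $\partial P$ these homotopies avoid $B^{-1}(0)$. So $B\circ T^n\pi\gamma$ has nonzero degree for every $n$, and hence has a zero. The nested compact sets $\{E\circ T^n\pi\gamma\ge a\}\subset P$ are therefore nonempty. A point of their intersection gives an orbit $z_{n+1}=Tz_n$ with
$$E(z_n)\downarrow c_\alpha,\qquad a\le c_\alpha\le\max_PE(\pi\gamma).$$

Along a subsequence, $z_n\to u$ pointwise. We have $F(C|x|^{-\beta})\in L^1$ and $f^{q'}\le CF$. By dominated convergence, $u\in\mathcal M$, $f(z_n)\to f(u)$ in $L^{q'}$ and $\int f(z_n)z_n\to\int f(u)u$. Hence $Tz_n\to Tu$ in $\mathcal D$, and by Fatou's lemma
$$c_\alpha=E(Tu)\le E(\hat u)\le E(u)\le c_\alpha .$$
So $\hat u=u$. We have found $u_\alpha\in\mathcal M$ with
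$$(-\Delta)^s_pu_\alpha=\Lambda_\alpha f(u_\alpha),\qquad E(u_\alpha)=c_\alpha,\qquad \Lambda_\alpha=\frac{c_\alpha}{q+O(\alpha)} .$$

*Step 2: the limit $\alpha\to0$.* Take $\alpha_n\to0$ with $c_{\alpha_n}\to c_0\in[a,\max_PQ\circ\gamma]$. By (2.3) the profiles of the $u_{\alpha_n}$ are bounded in $L^p$. Their $L^q$ norms are bounded below, and hence so are their suprema. We can therefore choose $A_n>0$ such that
$$v_n=A_n^{-1}u_{\alpha_n}(A_n^{-1/\beta}\,\cdot)\qquad\text{satisfies}\qquad\inf_nv_n(1)>0. \tag{4.9}$$
These functions solve $(-\Delta)^s_pv_n=g_n(v_n)$, where $g_n=G_n'$ and
$$G_n(t)=\Lambda_{\alpha_n}t^q\operatorname{sech}(b_n+\alpha_n\log t),\qquad b_n=\alpha_n\log A_n .$$
Along a subsequence, $b_n\to b\in[-\infty,\infty]$ and $v_n\to v\in\mathcal C$ pointwise. Then $(-\Delta)^s_pv=c_0\operatorname{sech}(b)\,v^{q-1}$. Since $v\neq0$, $b$ is finite. By Lemma 4.1, $v$ is bounded. By (4.8),
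$$qG_n(t)-tg_n(t)=\alpha_n\tanh(b_n+\alpha_n\log t)\,G_n(t). \tag{4.10}$$
Evaluated at $v_n$, this is nonnegative on a centered ball and nonpositive outside it. Its total integral is zero by (4.3). Hence (4.4) holds, and Lemma 4.2 shows that $v_n(0)$ is bounded along the subsequence. This reasoning applies to every choice of dilations satisfying (4.9).

Let $w_n$ be the profile of $v_n$. We claim that $w_n(\tau)\to0$ as $|\tau|\to\infty$, uniformly in $n$. As $\tau\to-\infty$, this holds because $w_n\le Ce^\tau$. If it failed as $\tau\to+\infty$, then along a subsequence there would be $\tau_n\to\infty$ with $\inf_nw_n(\tau_n)>0$. The dilates with profiles $w_n(\cdot+\tau_n)$ would satisfy (4.9), while their values $e^{\tau_n}v_n(0)$ at the origin would tend to infinity. We have just shown that this is impossible.

Since $w_n$ is bounded in $L^p\cap L^\infty$ and $q>p$, the claim gives $v_n\to v$ in $L^q$. Insert (4.10) into (4.3), divide by $\alpha_n$ and pass to the limit. This gives $\tanh b=0$, so $b=0$. From $\int G_n(v_n)=\Lambda_{\alpha_n}$ we get $\|v\|_q=1$, and then the equation gives $Q(v)=c_0$. The function $u=c_0^{1/(q-p)}v$ solves (1.1). It is bounded, continuous and positive by Lemma 4.1. ∎

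## 5. Proof of Theorem A

Assume (H). Fix an extremal $U\in\mathcal C$ whose profile $w$ satisfies $\int w^q=1$, so that $\mathcal E(w)=\mathcal S$. For $t\ge0$ define the overlap
$$\omega(t)=\int\min\{w(\tau),w(\tau+t)\}^q\,d\tau .$$

**Lemma 5.1.** *We have $\omega(t)\ge e^{-qt}$ for all $t\ge0$, and $\omega(L)\ge p^{-C}$.*

*Proof.* The first bound follows from (2.3).

The profile $w_0=e^{-|\tau|/p}$ satisfies $|Dw_0|\le(1+\frac1p)w_0$, so $\mathcal S\le C$. Thus $1=\int w^q\le C\sup w^{q-p}$ by (2.3), and there is $\tau_0$ with $w(\tau_0)\ge1-C/p$.

For $\tau\in[\tau_0-\frac1p,\tau_0]$ and $y\in[L+\frac1p,L+\frac2p]$, the interval $[\tau,\tau+y]$ contains $[\tau_0,\tau_0+L]$. The monotonicity of $U$ then gives $Dw(\tau,y)\ge e^{-C/p}Dw(\tau_0,L)$. By Lemma 2.1,
$$C\ge\mathcal E(w)\ge p^{-C}Dw(\tau_0,L)^p .$$
Hence $Dw(\tau_0,L)\le1+C\frac{\log p}p$, and
$$w(\tau_0+L)=e^Lw(\tau_0)-(e^L-1)Dw(\tau_0,L)\ge1-C\tfrac{\log p}p .$$
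By (2.3), both $w(\tau)$ and $w(\tau+L)$ are at least $1-C\frac{\log p}p$ for $\tau\in[\tau_0-\frac1p,\tau_0]$. Since $q\le p/\kappa$, this gives $\omega(L)\ge p^{-C}$. ∎

**Lemma 5.2.** *Let $u,V\in\mathcal C$, with $V$ an extremal, and put $\vartheta=\int\min\{u,V\}^q/\int V^q$. Then*
$$\mathcal N(\max\{u,V\})\le\mathcal N(u)+1-\vartheta .$$

*Proof.* The convexity of $|\cdot|^p$ gives the lattice inequality $E(\max\{u,V\})+E(\min\{u,V\})\le E(u)+E(V)$. For $\|\cdot\|_q^q$ the corresponding relation is an equality. The Sobolev inequality gives $E(\min\{u,V\})\ge\vartheta^{1-\varepsilon}E(V)\ge\vartheta E(V)$. Therefore, for all $t>0$,
$$I(t\max\{u,V\})\le I(tu)+(1-\vartheta)I(tV)\le c_*\big(\mathcal N(u)+1-\vartheta\big).\qquad∎$$

Fix an integer $k$ with $2\le k\le k_p$, and put $\ell=L/(2k)$. By Theorem C, after dilating $U$ we may assume that
$$\nu_U(A_0)\ge1-\eta,\qquad A_0=[\ell/2,3\ell/2]\subset\mathbb T. \tag{5.1}$$
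We now verify the hypotheses of Theorem 4.3.

**The map $B$.** Divide $\mathbb T$ into the $2k$ cells $[j\ell,(j+1)\ell)$, $0\le j<2k$. For a finite measure $\nu$ on $\mathbb T$, let $x_j$ be the mass of cell $j$, and set
$$B(\nu)=(x_{2i}-x_0,\ x_{2i+1}-x_1)_{i=1}^{k-1}\in\mathbb R^{2k-2},\qquad B(u)=B(\nu_u).$$
If $B(u)=0$, any two adjacent cells have total mass $1/k$. Then $\Theta(u)\le1/k$, and Theorem C gives
$$\mathcal N(u)\ge k(1-\eta)\qquad\text{on }B^{-1}(0). \tag{5.2}$$

**The family $\gamma$.** Let $P$ be the $(2k-2)$-dimensional product of simplices
$$P=\Big\{(m,t):\ m_i\ge0,\ \sum_{i=0}^{k-1}m_i=1,\ \ 0=t_0\le t_1\le\dots\le t_{k-1}\le L\Big\}.$$
Let $\gamma(m,t)\in\mathcal C$ be the function with profile $\max_im_i^{1/q}w(\cdot-t_i)$. The map $\gamma$ is continuous, since dilations and maxima act continuously on $\mathcal D$.

We apply Lemma 5.2 repeatedly. If some $m_i$ vanishes, it gives $\mathcal N(\gamma)\le k-1$. Otherwise we start with any two indices $i\ne j$, taking as $V$ the term with the smaller mass, and then add the remaining terms. This gives $\mathcal N(\gamma)\le k-\omega(|t_i-t_j|)$.

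On $\partial P$, either some $m_i$ vanishes, or two of the $t_i$ coincide, or $t_{k-1}-t_0=L$. By Lemma 5.1,
$$\mathcal N(\gamma)\le k-e^{-qL}\ \text{ on }P,\qquad \mathcal N(\gamma)\le k-p^{-C}<k(1-\eta)\ \text{ on }\partial P. \tag{5.3}$$

**The degree.** Let $\nu^0=\nu_{\gamma(m,t)}$. Let $\nu^1=\sum_im_i\lambda_i$, where $\lambda_i$ is the uniform probability measure on $A_0+t_i$. The $q$-th power of the profile of $\gamma(m,t)$ has integral at least $\max_i m_i\ge1/k$. So by (5.1), any convex combination $\nu$ of $\nu^0$ and $\nu^1$ gives mass at most $k\eta$ to the complement of $\bigcup_{m_i>0}(A_0+t_i)$.

Suppose that $(m,t)\in\partial P$ and $B(\nu)=0$. Then all $k$ cells of one parity have mass at least $1/(2k)$. The union above consists of at most $k-1$ arcs of length $\ell$, and each overlaps at most one cell of that parity in positive length. So one of these cells has mass at most $k\eta<1/(2k)$, a contradiction. Thus $B\circ\gamma$ has the same degree as $(m,t)\mapsto B(\nu^1)$.

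Now let $B(\nu^1)=0$. Then $(m,t)$ is an interior point, so $m_0>0$. Hence $x_0,x_1>0$, and so all $2k$ cells have positive mass. Each $\lambda_i$ charges at most two cells, and they are adjacent. Consequently the $\lambda_i$ charge disjoint pairs of cells. Since $\lambda_0$ charges $\{0,1\}$, these pairs are the sets $\{2j,2j+1\}$. It follows that every cell has mass $m_0/2$. Hence $m_i=1/k$ and $t_i=2i\ell$ for all $i$.

Near this unique zero write $t_i=(2i+z_i)\ell$, with $z_0=0$. Then
$$x_{2i}=m_i(\tfrac12-z_i),\qquad x_{2i+1}=m_i(\tfrac12+z_i).$$
The sum and the difference of the $i$-th pair of components of $B(\nu^1)$ are $m_i-m_0$ and $2m_iz_i$. So the zero is nondegenerate, and the degree is $\pm1$.

By (5.2) and (5.3), Theorem 4.3 applies with $a=S\,(k(1-\eta))^\varepsilon$. It gives a bounded continuous solution $u_k\in\mathcal C$ of (1.1) with
$$k(1-\eta)\le\mathcal N(u_k)\le k-e^{-qL}.$$
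Since $I(u_k)=c_*\mathcal N(u_k)$ and $k\le\sqrt p$, Theorem A follows. ∎

**Proof of Corollary B.** The functions $(u_2-1/n)_+$ have compact support and converge to $u_2$ in $\mathcal D$. Along this sequence $I\to I(u_2)\in(c_*,2c_*)$ and $\|I'\|_{\mathcal D^*}\to0$. Translate and dilate the functions so that their supports shrink to a point of $\Omega$. This preserves $I$, $\|I'\|_{\mathcal D^*}$ and $E$. The new sequence tends weakly to $0$, while $E$ stays bounded away from $0$. ∎

## 6. Proof of Theorem D

First let $N,s,p$ be arbitrary, with constants depending on them. For $t\ge0$ put $U_t=(t^{p'}+|x|^{p'})^{-\beta}$. Fix a nonzero radial function $\varphi\ge0$ in $C_c^\infty(\{1<|x|<2\})$, and set
$$\Psi(t)=\iint J(\delta U_t)\,\delta\varphi\,dK .$$
Suppose that $(-\Delta)^s_pU_1=\Lambda U_1^{q-1}$ with $\Lambda>0$. By scaling, $(-\Delta)^s_pU_t=\Lambda t^{sp'}U_t^{q-1}$. So for small $t>0$,
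$$c\,t^{sp'}\le\Psi(t)\le C\,t^{sp'}. \tag{6.1}$$

The integral $\Psi(0)$ converges absolutely, because $U_0^{p-1}=|x|^{\sigma-N}$ is locally integrable and $U_0$ is bounded and Lipschitz away from the origin. Moreover $\Psi(0)=0$, as is known from [BMS]. Indeed $U_0=e^{-p'\tau}$, so by (2.1) the density of $J(\delta U_0)\,dK$ does not depend on $\tau$. For each $y$, the integral of $\delta\varphi$ in $\tau$ vanishes.

By Cauchy's mean value theorem, $\delta U_t=\vartheta\,\delta U_0$, where $\vartheta=(1+(t/\rho)^{p'})^{-\beta-1}$ for some $\rho$ between $|x|$ and $|x'|$. Thus the pairs with $|x|,|x'|\ge1/2$ contribute $O(t^{p'})$ to $\Psi(t)-\Psi(0)$, and
$$\Psi(t)=2\iint_{|x'|<1/2,\ |x|>1}(1-\vartheta^{p-1})\big(U_0(x')-U_0(x)\big)^{p-1}\varphi(x)\,dK+O(t^{p'}).$$
In this integral, $(U_0(x')-U_0(x))^{p-1}$ is comparable to $|x'|^{\sigma-N}$, and
$$0\le1-\vartheta^{p-1}\le C\min\{1,(t/|x'|)^{p'}\}.$$
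For $|x'|<t$ we also have $\vartheta\le U_t(x')/(U_0(x')-1)\le2^{-\beta}+o(1)$ as $t\to0$. Therefore
$$c\,t^{sp}-Ct^{p'}\le\Psi(t)\le C\,t^{\min\{sp,\,p'\}}\log(1/t).$$
If $p>2$, then $sp'<\min\{sp,p'\}$, and the upper bound contradicts (6.1). If $p<2$, then $sp<sp'<p'$, and the lower bound contradicts (6.1). This proves the first assertion.

Now assume (H), and let $w$ be the profile of $U_1$. The function $e^{\tau/(p-1)}w(\tau)=U_1/U_0$ is nondecreasing in $\tau$. Hence $w(\tau+y)^q\ge c\,w(\tau)^q$ for $0\le y\le L$, with $c=c(\kappa)$. The density of $\nu_{U_1}$ on $\mathbb T$ is therefore at most $C/L$, and $\Theta(U_1)\le C/k_p$. Theorem C gives $\mathcal N(U_1)\ge c\,k_p$. ∎
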